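\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\title{The entropy of real polynomials is H\"older continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that topological entropy is H\"older continuous on the space of real polynomials of bounded degree which preserve an interval, with an exponent that does not degenerate at the boundary of chaos. This extends to all degrees a theorem of Guckenheimer on the quadratic family. The same conclusion holds in every real-analytic family of interval maps. Both facts follow from a quantitative form of lower semicontinuity, valid for arbitrary continuous perturbations. As an application, the bifurcation locus of the entropy along a Lipschitz path of polynomials has local Hausdorff dimension bounded below in terms of the degree alone.
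\end{abstract}

\section{Introduction}

The topological entropy of a piecewise monotone map $f:[0,1]\to[0,1]$ is the growth rate
$$h(f)=\lim_{n\to\infty}\frac1n\log\ell(f^n),$$
where $\ell$ counts the \emph{laps}, that is, the maximal intervals of monotonicity. We are interested in how $h$ varies on the space
$$\PP_d:=\{f\in\RR[x] \ :\ \deg f\le d,\ \ f([0,1])\subseteq[0,1]\},$$
which we endow with the supremum norm $\|\cdot\|$ on $[0,1]$.

Entropy is continuous on $\PP_d$ (see \cite{MS}, \cite{MT}, \cite{Yo}). For the quadratic family, Guckenheimer \cite{Gu} proved in 1980 that it is H\"older continuous, and Dobbs and Mihalache \cite{DM} later found the local exponent at almost every parameter. To our knowledge, H\"older continuity has remained open for every $d\ge3$. The general moduli of continuity that we are aware of come from estimates on tail entropy and are of logarithmic type \cite{BLY}. Our first result settles the question.

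\begin{theorem}\label{poly}
For every $d$ there exist $C,\alpha>0$ such that
$$|h(f)-h(g)|\le C\|f-g\|^\alpha\qquad\forall f,g\in\PP_d.$$
\end{theorem}

Critical points are allowed to be degenerate or non-real, and the entropy is allowed to vanish. This last point is the main difficulty. Perturbative methods, such as that of \cite{KL}, rely on a gap which closes as $h\to0$, so they say nothing uniform near the \emph{boundary of chaos}, the boundary of the set $\{h=0\}$. In degree two, the transition to chaos happens at the Feigenbaum parameter alone. In higher degree it happens along a complicated set, with several critical points interacting.

\medskip
\noindent\textbf{Continuous perturbations.}
We will use only the following property of polynomials.

\begin{definition}
Given an integer $d\geq1$, we denote by $\NN_d$ the set of $C^1$ maps $f:[0,1]\to[0,1]$ such that
\begin{equation}\label{form}
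|f'(x)|=e^{\varphi(x)}\prod_{j=1}^m|x-c_j|^{r_j},
\end{equation}
where $0\le m\le d$, $c_j\in\CC$, $1/d\le r_j\le d$, and $\varphi$ is a $C^2$ function with $|\varphi'|,|\varphi''|\le d$.
\end{definition}

\noindent\textbf{Examples:}
\begin{enumerate}
\item every non-constant element of $\PP_d$ belongs to $\NN_d$;
\item the power-law maps $x\mapsto a(1-|2x-1|^r)$, with $0<a\le1$, belong to $\NN_d$ when $1/d\le r-1\le d$;
\item a $C^4$ map whose critical points are interior and non-degenerate has a $C^4$ neighbourhood contained in some $\NN_d$.
\end{enumerate}

Misiurewicz \cite{Mi} showed that entropy is lower semicontinuous on the space of all continuous interval maps. We prove that on $\NN_d$ this holds at a uniform H\"older rate.

\begin{theorem}\label{main}
For every $d$ there exist $C,\alpha>0$ such that, for each $f\in\NN_d$ and each continuous map $g:[0,1]\to[0,1]$,
$$h(g)\ge h(f)-C\|f-g\|^\alpha.$$
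In particular, $h$ is H\"older continuous on $\NN_d$ for the supremum norm.
\end{theorem}

Theorem \ref{poly} is a special case, since constant maps have zero entropy. Another consequence is the following.

\begin{corollary}\label{analytic}
Let $K\subset\RR^k$ be compact, and let $(f_t)_{t\in K}$ be self-maps of $[0,1]$ such that $(t,x)\mapsto f_t(x)$ is real-analytic near $K\times[0,1]$. Then $t\mapsto h(f_t)$ is H\"older continuous on $K$.
\end{corollary}

\medskip
\noindent\textbf{The bifurcation locus.}
For a path of maps $(f_t)$, let $\EE$ be the set of parameters near which $t\mapsto h(f_t)$ is not constant. Theorem \ref{main} prevents this set from being thin anywhere.

\begin{corollary}\label{locus}
Let $(f_t)_{t\in[0,1]}$ be a path in $\PP_d$ or in $\NN_d$ which is Lipschitz for the supremum norm. Then, for every open interval $I$ which meets $\EE$,
$$\textup{H.dim }(\EE\cap I)\ge\alpha,$$
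where $\alpha=\alpha(d)$ is the exponent of Theorem \ref{main}.
\end{corollary}

We do not determine the best exponent, and the one given by our proof is very small. It must, however, tend to zero with the degree.

\begin{proposition}\label{sharp}
If $d$ is even, any exponent for which Theorem \ref{poly} holds satisfies $\alpha\le\log2/\log(2d)$.
\end{proposition}

\medskip
\noindent\textbf{Tuning.}
Our strategy has a parallel in the work of Carminati and Tiozzo \cite{CT} on numbers of bounded type. They study a dimension function first at untuned parameters, and then carry the information through the period-doubling cascade by renormalization. Its modulus of continuity at the end of the cascade results from comparing two rates. After $n$ doublings the dimension is of order $2^{-n}$, while the tuning window has size roughly $\exp(-c2^n)$. Their function is therefore not H\"older continuous, and their bifurcation locus has local dimension zero at the Feigenbaum point.

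We make a similar comparison for smooth maps, where it has the opposite outcome. There are three steps.
\begin{enumerate}
\item The role of untuned parameters is played by maps with $h\ge\frac12\log2$. For these we prove the estimate directly, with constants which depend only on a few a priori bounds (Section \ref{large}).
\item A map of smaller entropy is brought to this case by $n$ period-doubling renormalizations. The return maps obey the a priori bounds at all levels, and their domains have length at least $e^{-Cn}$ (Section \ref{renorm}).
\item Thus $n$ renormalizations magnify a perturbation at most exponentially in $n$, while the entropy at stake is of order $2^{-n}$. Balancing the two gives a power law (Section \ref{regularity}).
\end{enumerate}
No convergence or hyperbolicity of renormalization is needed.

\medskip
\noindent\textbf{Other relations.}
Several ingredients are classical. The first step is a first-return construction in the spirit of Hofbauer and Young towers. The second combines Sullivan's smallest interval argument with cross-ratio estimates; see \cite{dMvS}, and \cite{vSV} for real bounds for an individual multimodal map. We give full proofs because our constants must remain uniform when critical points collide or leave the real axis. Lemma \ref{split} is a positive-entropy version of the familiar splitting of limit sets for maps of zero entropy (see \cite{BC}, \cite{Ru}).

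The regularity of entropy as a function of the external angle is a different problem, in which H\"older continuity does fail at some points of zero entropy; see \cite{Ju}, \cite{Ti} and the recent \cite{Ke}. For monotonicity of entropy on spaces of real polynomials we refer to \cite{BvS}, and for the power-law family to \cite{BR}.

\section{Preliminaries}

\subsection{Entropy of interval maps}

Besides the variational principle and the identity $h(f^p)=p\,h(f)$, we will use three standard facts about a continuous self-map $G$ of a compact interval (see \cite{ALM}, \cite{Ru}).
\begin{enumerate}
\item[(E1)] If a closed interval $Q$ contains $n$ closed intervals with disjoint interiors, and the image of each of them contains $Q$, then $h(G)\ge\log n$.
\item[(E2)] If $G$ is piecewise monotone, then $h(G)=\max\{0,\lim\frac1k\log\mathrm{Var}(G^k)\}$, where $\mathrm{Var}$ is the total variation \cite{MS}.
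\item[(E3)] If $G^n(x)\le x<G(x)$ or $G(x)<x\le G^n(x)$ for some odd $n$, then $G$ has a periodic point of odd period greater than $1$ \cite{LMPY}. In this case $h(G)>\frac12\log2$ \cite{BGMY}.
\end{enumerate}

\subsection{Distortion and cross-ratios}

From now on $d$ is fixed, and $C$ stands for positive constants depending only on $d$.

It is convenient to extend each $f\in\NN_d$ to the real line. We extend $\varphi$ to a $C^2$ function with $|\varphi-\varphi(0)|\le C$ and $|\varphi''|\le C$. We then continue $f$ as a $C^1$ map satisfying \eqref{form} and monotone on each component of $\RR\setminus[0,1]$. The extension is proper, and it is $C^3$ away from the real $c_j$.

\begin{lemma}\label{markov}
Let $f\in\NN_d$ and let $I$ be a bounded interval.
\begin{enumerate}
\item[(i)] On the concentric interval of length $3|I|$ we have $|f'|\le C|f(I)|/|I|$.
\item[(ii)] If $c,x\in I$ and $f'(c)=0$, then
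$$|f'(x)|\le C\left(\frac{|x-c|}{|I|}\right)^{1/d}\frac{|f(I)|}{|I|}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho_j:=|I|+\mathrm{dist}(c_j,I)$ and $w:=e^{\varphi(0)}\prod\rho_j^{r_j}$. On the larger interval $|x-c_j|\le2\rho_j$, hence $|f'|\le Cw$. In case (ii) the point $c$ is one of the $c_j$, and the corresponding factor improves this bound by $(|x-c|/|I|)^{1/d}$.

It remains to see that $w\le C|f(I)|/|I|$. Cut $I$ into $d+1$ equal parts. One of them contains no $\mathrm{Re}\,c_j$ in its interior. On the middle third of that part, $f$ is monotone and $|x-c_j|\ge\rho_j/(6d+6)$ for all $j$. Integrating $|f'|$ there gives the claim.
\end{proof}

For a monotone map $\psi$, write $D_\psi(x,y):=|\psi(x)-\psi(y)|/|x-y|$. The \emph{cross-ratio distortion} on a quadruple $x_1<x_2<x_3<x_4$ is
$$B(\psi):=\frac{D_\psi(x_1,x_4)\,D_\psi(x_2,x_3)}{D_\psi(x_1,x_2)\,D_\psi(x_3,x_4)}.$$
It is multiplicative under composition. It is controlled by the Schwarzian derivative $S\psi:=(\psi''/\psi')'-\frac12(\psi''/\psi')^2$ as follows.

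\begin{lemma}\label{cross}
Let $\psi$ be $C^3$ with $\psi'\ne0$ on an open interval $T$. If $S\psi\le2\omega^2$ on $T$ and $0<\omega|T|\le1$, then $B(\psi)\ge\exp(-\omega^2|T|^2)$ for all quadruples in $T$.
\end{lemma}

\begin{proof}
We may assume that $\psi$ is increasing. We have
$$-\log B(\psi)=\int_{x_1}^{x_3}\!\!\int_{x_2}^{x_4}\partial_x\partial_y\log D_\psi\,dy\,dx,\qquad
\partial_x\partial_y\log D_\psi=\frac1{v(y)^2}-\frac1{(y-x)^2},$$
where $v(y):=(\psi(y)-\psi(x))/\sqrt{\psi'(x)\psi'(y)}$. The function $v$ solves $v''=-\frac12(S\psi)v$ with $v(x)=0$ and $v'(x)=1$. By Sturm comparison, $|v(y)|\ge\omega^{-1}\sin u$, where $u:=\omega|y-x|\le1$. Hence the integrand is at most $\omega^2(\sin^{-2}u-u^{-2})\le\omega^2$.
\end{proof}

\section{Maps of large entropy}\label{large}

\begin{definition}
Given $\Lambda\ge2$, let $\FF(\Lambda)$ be the set of $C^1$, piecewise strictly monotone maps $F:[0,1]\to[0,1]$ with at most $\Lambda$ laps, such that
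$$|F'(x)|\le\Lambda\qquad\text{and}\qquad|F'(x)|\le\Lambda|x-x_0|^{1/d}$$
for every $x$ and every turning point $x_0$.
\end{definition}

The goal of this section is the following estimate. In its proof, constants may also depend on $\Lambda$.

\begin{proposition}\label{base}
There exist $C,\beta>0$, depending only on $\Lambda$ and $d$, with the following property. If $F\in\FF(\Lambda)$ and $h(F)\ge\frac12\log2$, then every continuous $G:[0,1]\to[0,1]$ satisfies
$$h(G)\ge h(F)-C\|F-G\|^\beta.$$
\end{proposition}

\subsection{Returns to large scale}

Set $\rho:=2^{1/4}$, and define $\sigma\in(0,\frac14]$ by $\Lambda^\sigma=\rho$. Choose $\eta\in(0,1)$, and then $\eps=1/N$ with $N$ an integer, so that
\begin{equation}\label{scales}
\Lambda(\Lambda\eta^{1/d})^\sigma\le1,\qquad2(2\eps)^\sigma\le\eta^\sigma.
\end{equation}
Note that $\eps\le\eta/32$. We divide $[0,1]$ into $N$ closed intervals of length $\eps$, called \emph{cells}.

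Fix a cell $Q$. We define families $\Act_k$ of \emph{active} intervals $P\subseteq Q$, such that $F^k$ is monotone on $P$ and $|F^k(P)|\le\eta$. We start from $\Act_0:=\{Q\}$. Given $P\in\Act_{k-1}$, cut it at the points which $F^{k-1}$ sends to turning points. This produces at most $\Lambda$ intervals $P'$, on each of which $F^k$ is monotone.
\begin{itemize}
\item If $|F^k(P')|\le\eta$, we put $P'$ in $\Act_k$.
\item Otherwise, consider the cells contained in $F^k(P')$ and at distance at least $\eps$ from both of its endpoints. Let $K\subset P'$ be the interval which $F^k$ maps onto their union. We call $K$ a \emph{block of time $k$}, with \emph{parent} $P'$. The closures of the two components of $P'\setminus K$ are put in $\Act_k$; their images have length at most $2\eps$.
\end{itemize}

\begin{lemma}\label{tail}
There are at most $\eta^{-\sigma}\rho^k$ blocks of time $k$ in $Q$, and
$$\sum_{P\in\Act_k}|F^k(P)|\le\rho^k.$$
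\end{lemma}

\begin{proof}
Let $W_k:=\sum_{P\in\Act_k}|F^k(P)|^\sigma$. If $P\in\Act_{k-1}$ is not cut, then $|F^k(P)|^\sigma\le\rho\,|F^{k-1}(P)|^\sigma$. If it is cut, then $F^{k-1}(P)$ lies within $\eta$ of a turning point, so $|F'|\le\Lambda\eta^{1/d}$ there. By \eqref{scales}, its pieces then satisfy $\sum|F^k(P')|^\sigma\le|F^{k-1}(P)|^\sigma$. Summing over all pieces formed at time $k$, we get
$$\sum_{P'}|F^k(P')|^\sigma\le\rho W_{k-1}.$$
Each parent contributes more than $\eta^\sigma$ to this sum. Again by \eqref{scales}, the two active intervals which replace it contribute at most $\eta^\sigma$ to $W_k$. Hence $W_k\le\rho W_{k-1}\le\rho^k$, and both claims follow.
\end{proof}

\subsection{Persistence of returns}

Let $\Gamma_m$ be the graph whose vertices are the cells, with one edge of \emph{duration} $k$ from $Q$ to $Q'$ for each block $K\subset Q$ of time $k\le m$ such that $Q'\subseteq F^k(K)$. Let $L_n(Q)$ be the number of loops at $Q$ of total duration $n$.

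\begin{lemma}\label{robust}
Let $G:[0,1]\to[0,1]$ be continuous, and set $\delta:=\|F-G\|$. If $\delta\Lambda^{2m}\le\eps/3$, then $h(G)\ge\frac1n\log L_n(Q)$ for all $n\ge1$ and all $Q$.
\end{lemma}

\begin{proof}
Put $t:=\delta\Lambda^m$, so that $\|G^k-F^k\|\le t$ for $k\le m$. For a block $K$ of time $k\le m$, let $K^+$ be the subinterval of its parent which $F^k$ maps onto the closed $t$-neighbourhood of $F^k(K)$. Then $G^k(K^+)\supseteq F^k(K)$.

We claim that the intervals $K^+$ have disjoint interiors. Let $K$ and $\tilde K$ be distinct blocks, of times $k\le\tilde k$. If their parents have disjoint interiors, there is nothing to prove. Otherwise, the parent $\tilde P$ of $\tilde K$ lies in one of the two active intervals adjacent to $K$. Suppose that $x\in K^+\cap\tilde K^+$. Some endpoint $e$ of $\tilde P$ lies between $x$ and $K$, so $|F^k(x)-F^k(e)|\le t$. Therefore
$$|F^{\tilde k}(x)-F^{\tilde k}(e)|\le\Lambda^mt\le\eps/3.$$
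This is impossible, because $F^{\tilde k}(\tilde K^+)$ is at distance at least $\eps-t\geq 2\eps/3$ from the endpoints of $F^{\tilde k}(\tilde P)$.

For each edge given by $K$ and $Q'$, choose a minimal closed subinterval of $K^+$ which $G^k$ maps onto $Q'$. Its interior is mapped to the interior of $Q'$, so different edges receive intervals with disjoint interiors. Pulling back in the same way along loops, we find $L_n(Q)$ subintervals of $Q$ with disjoint interiors, each mapped onto $Q$ by $G^n$. We conclude by (E1).
\end{proof}

\noindent\textit{Proof of Proposition \ref{base}.}
Let $s:=e^{h(F)}\ge\sqrt2$. Denote by $M_k(Q,Q')$ the number of blocks $K\subset Q$ of time $k$ with $Q'\subseteq F^k(K)$, and consider the $N\times N$ matrices
$$M(z):=\sum_{k\ge1}M_kz^k,\qquad M^{(m)}(z):=\sum_{k=1}^mM_kz^k.$$
By Lemma \ref{tail}, the first series converges for $0<z<1/\rho$. We write $r(\cdot)$ for the spectral radius.

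We first show that $r(M(1/s))\ge1$. Let $V_k$ be the vector whose entries are the variations of $F^k$ on the cells. Each cell is the union of its blocks of time at most $k$ and of its intervals in $\Act_k$. Hence
$$V_k=\sum_{j=1}^kM_jV_{k-j}+R_k,$$
where the entries of $R_k$ lie in $[0,\rho^k]$ by Lemma \ref{tail}. If $r(M(1/s))<1$, then $r(M(z))<1$ for some $z\in(1/s,1/\rho)$. Consequently
$$\sum_kV_kz^k=\sum_{n\ge0}M(z)^n\sum_kR_kz^k<\infty,$$
which contradicts (E2).

Next, the entries of $M(1/s)$ are at most $C$, and they differ from those of $M^{(m)}(1/s)$ by at most $C(\rho/s)^m\le C2^{-m/4}$. If $\lambda$ is an eigenvalue of $M(1/s)$ with $|\lambda|\ge1$, it follows that $|\det(\lambda-M^{(m)}(1/s))|\le C2^{-m/4}$. So some eigenvalue of $M^{(m)}(1/s)$ is within $C2^{-m/(4N)}$ of $\lambda$, and
$$r_m:=\min\{1,r(M^{(m)}(1/s))\}\ge1-C2^{-m/(4N)}.$$

Let $m$ be so large that the right-hand side is at least $1/2$, and put $z:=1/(sr_m)$. Entrywise we have $M^{(m)}(z)\ge r_m^{-1}M^{(m)}(1/s)$, so $r(M^{(m)}(z))\ge1$. By Perron--Frobenius theory, some diagonal entry of $\sum_jM^{(m)}(z)^j$ is infinite. In other words, $\sum_nL_n(Q)z^n=\infty$ for some cell $Q$. When $\delta\Lambda^{2m}\le\eps/3$, Lemma \ref{robust} therefore gives
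$$h(G)\ge-\log z\ge h(F)-C2^{-m/(4N)}.$$
For small $\delta>0$, take the largest such $m$. This proves the claim with $\beta=\log2/(8N\log\Lambda)$. For the remaining $\delta>0$ it suffices to enlarge $C$, since $h(F)\le\log\Lambda$. \qed

\section{Renormalization}\label{renorm}

Let $f\in\NN_d$. A \emph{cycle} of period $p$ is a family $J_0,\dots,J_{p-1}$ of non-degenerate closed subintervals of $[0,1]$, with disjoint interiors, such that $f(J_i)=J_{i+1}$ with indices taken modulo $p$. We also regard $[0,1]$ as a cycle of period $1$. We always label a cycle so that $J:=J_0=J_p$ is a shortest interval, and we call $F:=f^p|_J$ its \emph{return map}.

\subsection{Bounds for return maps}

\begin{proposition}\label{bounds}
There exists $\Lambda=\Lambda(d)\ge2$ such that the following hold for every $f\in\NN_d$ and every cycle.
\begin{enumerate}
\item For $0\le i\le p$, we have $|(f^{p-i})'|\le\Lambda$ on $J_i$.
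\item After an affine rescaling of $J$ to $[0,1]$, the return map belongs to $\FF(\Lambda)$.
\item If $g:[0,1]\to[0,1]$ is continuous and $\delta:=\|f-g\|$ satisfies $\Lambda p\delta<|J|/2$, then $|g^p-f^p|\le\Lambda p\delta$ on $J$.
\end{enumerate}
\end{proposition}

Let $U_p\subset T_p$ be the open intervals concentric with $J$, of lengths $2|J|$ and $3|J|$. For $i=p-1,\dots,0$, let $U_i$ and $T_i$ be the components of $f^{-1}(U_{i+1})$ and $f^{-1}(T_{i+1})$ which contain $J_i$. These are bounded intervals, and $f$ maps their endpoints to endpoints of $U_{i+1}$ and $T_{i+1}$, respectively. The proposition rests on the following estimate.

\begin{lemma}\label{koebe}
For $0\le i\le j\le p$, we have $|(f^{j-i})'|\le C|U_j|/|U_i|$ on $U_i$.
\end{lemma}

\begin{proof}
\emph{Overlaps.} Since $J$ is shortest, $T_p$ contains no other interval of the cycle. Applying $f^{p-i}$, we see that $T_i$ contains no interval of the cycle other than $J_i$. So if $x\in T_i$, then either $J_i$ contains $x$, or it is the nearest interval of the cycle lying entirely on one side of $x$. Hence
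\begin{equation}\label{overlap}
\text{every point belongs to at most four of }T_0,\dots,T_{p-1}.
\end{equation}

\emph{Regular steps.} For $1\le l\le m$ put $a_l:=\mathrm{Re}\,c_l$, $b_l:=|\mathrm{Im}\,c_l|$ and $Z_l:=[a_l-b_l,a_l+b_l]$. Put also $b_0:=1$ and $Z_0:=[0,1]$. By \eqref{form}, away from critical points,
$$Sf\le\left(\frac{f''}{f'}\right)'=\varphi''+\sum_{l=1}^m r_l\,\frac{b_l^2-(x-a_l)^2}{|x-c_l|^4}.$$
The $l$-th term of the sum is negative outside $Z_l$, and at most $d/b_l^2$ on it. Let $E_i$ be the set of indices $l\ge0$ such that $T_i$ meets $Z_l$; it always contains $0$. If $T_i$ contains no critical point, we obtain
$$Sf\le2\omega_i^2:=A\sum_{l\in E_i}b_l^{-2}\qquad\text{on }T_i,$$
for a constant $A=A(d)\ge1$. Fix $\theta\in(0,1)$ with $A(d+1)\theta^2\le1$. We call the step $i<p$ \emph{regular} if $|T_i|\le\theta b_l$ for all $l\in E_i$, and \emph{singular} otherwise.

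There are at most $C$ singular steps. Indeed, suppose that $l\in E_i$ and $|T_i|>\theta b_l$. If $b_l=0$, then $T_i$ contains $c_l$. If $b_l>0$, then $T_i$ contains one of the at most $2/\theta+3$ multiples of $\theta b_l$ lying within $\theta b_l$ of $Z_l$. In both cases \eqref{overlap} applies.

At a regular step, $f$ is a diffeomorphism from $T_i$ onto $T_{i+1}$, and $\omega_i|T_i|\le1$. The regular $T_i$ which meet a given $Z_l$ lie in an interval of length $4b_l$. By \eqref{overlap}, their total length is at most $16b_l$. Therefore $\sum\omega_i^2|T_i|^2\le C$, the sum being over regular steps. By Lemma \ref{cross}, there is $\kappa=\kappa(d)>0$ such that
\begin{equation}\label{kappa}
B(f^{j-i})\ge\kappa\ \text{ on }T_i\quad\text{whenever the steps }i,\dots,j-1\text{ are regular}.
\end{equation}
By continuity, the quadruples in \eqref{kappa} may include the endpoints of $T_i$.

\emph{Space.} We say that the index $i$ has \emph{space} $\tau$ if both components of $T_i\setminus U_i$ have length at least $\tau|U_i|$. The index $p$ has space $1/4$.

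Suppose that $i+1$ has space $\tau$, and let $R$ be a component of $T_i\setminus U_i$. Then $|f(R)|\ge\tau|U_{i+1}|$. If $|R|\le|U_i|$, Lemma \ref{markov}(i) gives $|f(R)|\le C|R|\,|U_{i+1}|/|U_i|$. Thus $i$ has space $\min\{1,\tau/C\}$.

Suppose instead that $j$ has space $\tau$ and that the steps $i,\dots,j-1$ are regular. If $R,R'$ are the components of $T_i\setminus U_i$, then \eqref{kappa} gives
$$\frac{|U_i|}{\min\{|R|,|R'|\}}\le\frac{|T_i|\,|U_i|}{|R|\,|R'|}\le\frac1\kappa\left(\frac1{\tau^2}+\frac2\tau\right).$$
The chain consists of at most $C$ singular steps and regular runs. Hence all indices have space $\tau_0=\tau_0(d)>0$.

\emph{Derivatives.} Let the steps $i,\dots,j-1$ be regular, let $\psi:=f^{j-i}$, and let $x\in U_i$. Let $y$ be an endpoint of $U_i$ farthest from $x$, and let $e$ be the endpoint of $T_i$ on the same side. Apply \eqref{kappa} to the points $x,x',y,e$ and let $x'\to x$. We get
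$$|\psi'(x)|\le\frac1\kappa\,D_\psi(x,y)\,\frac{D_\psi(x,e)}{D_\psi(y,e)}\le\frac1\kappa\cdot\frac{2|U_j|}{|U_i|}\left(1+\frac1{\tau_0}\right).$$
For a singular step, $|f'|\le C|U_{i+1}|/|U_i|$ on $U_i$ by Lemma \ref{markov}(i). The lemma follows by multiplying at most $C$ inequalities of these two kinds.
\end{proof}

\noindent\textit{Proof of Proposition \ref{bounds}.}
1. We have $|U_p|=2|J|$ and $|U_i|\ge|J_i|\ge|J|$. So Lemma \ref{koebe} gives $|(f^{p-i})'|\le\Lambda$ on all of $U_i$, once $\Lambda$ is large enough.

2. If $f$ has $n_i$ turning points in the interior of $J_i$, then $F$ has at most $\prod(1+n_i)\le2^d$ laps. Let $x_0$ be a turning point of $F$, and choose $k<p$ such that $c:=f^k(x_0)$ is a critical point of $f$. For $x\in J$, Lemma \ref{koebe} yields
$$\frac{|f^k(x)-c|}{|U_k|}\le C\frac{|x-x_0|}{|U_0|}\le C\frac{|x-x_0|}{|J|}.$$
We use Lemma \ref{markov}(ii) at step $k$, and Lemma \ref{koebe} before and after it. This gives
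$$|F'(x)|\le C\,\frac{|U_k|}{|U_0|}\left(\frac{|x-x_0|}{|J|}\right)^{1/d}\frac{|U_{k+1}|}{|U_k|}\cdot\frac{|U_p|}{|U_{k+1}|}\le C\left(\frac{|x-x_0|}{|J|}\right)^{1/d}.$$
Together with 1., this proves the claim after enlarging $\Lambda$.

3. Let $x\in J$ and $x_i:=g^i(x)$. We show by induction that
$$x_i\in U_i\qquad\text{and}\qquad|f^{p-i}(x_i)-F(x)|\le\Lambda i\delta.$$
This is clear for $i=0$. Assume it for some $i<p$, and move from $f(x_i)\in U_{i+1}$ to $x_{i+1}$ along a segment of length at most $\delta$. As long as the moving point is in $U_{i+1}$, its image under $f^{p-i-1}$ stays within $\Lambda(i+1)\delta<|J|/2$ of $F(x)\in J$. The endpoints of $U_{i+1}$, however, are mapped to points at distance $|J|/2$ from $J$. So the segment remains in $U_{i+1}$, which completes the induction. The case $i=p$ is the claim. \qed

\subsection{Period doubling}

We now show that small entropy forces a doubling of the period.

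\begin{lemma}\label{split}
Let $F$ be a continuous, piecewise strictly monotone self-map of a compact interval $J$, with $h(F)<\frac12\log2$. Let $\nu$ be a non-atomic ergodic invariant probability measure. Then there exist closed intervals $J',J''\subset J$ with disjoint interiors, such that
$$F(J')=J'',\qquad F(J'')=J',\qquad\nu(J'\cup J'')=1.$$
\end{lemma}

\begin{proof}
Put $G:=F^2$. Write $\nu=\frac12(\nu_1+\nu_2)$, where $\nu_1,\nu_2$ are ergodic for $G$, are exchanged by $F$, and may a priori coincide. Let $S_i$ be the support of $\nu_i$, and let $H_i$ be its convex hull.

For $\nu_1$-almost every $x$, we have $F(x)\ne x$ and the odd iterates of $x$ are dense in $S_2$. By (E3), all these iterates lie on the same side of $x$. Hence $S_1$ does not meet the interior of $H_2$. In the same way, $S_2$ does not meet the interior of $H_1$. Since there are no atoms, $H_1\ne H_2$, and so these two intervals have disjoint interiors. Say that $b:=\max S_1\le a:=\min S_2$. As $F(b)\ge a$ and $F(a)\le b$, the map $F$ has a fixed point $z\in[b,a]$.

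We claim that $S_1$ lies in a $G$-invariant closed interval to the left of $z$. Let $w$ be the smallest fixed point of $G$ in $[b,z]$. There exists $b'<b$ such that $G<w$ on $[b',w)$. Indeed, if $w>b$, then $G(b)<b$, and so $G(x)<x$ on $[b,w)$. If $w=b$, then $G$ is strictly monotone on a left neighbourhood of $b$. It must be increasing there, because $S_1$ is $G$-invariant and accumulates at $b$.

Let $y$ be the largest point to the left of $b'$ with $G(y)=w$, or $y:=\min J$ if there is none. Then $G\le w$ on $[y,w]$. If we had $G(x)<y$ for some $x\in[y,w]$, the images of $[y,x]$ and $[x,w]$ would both contain $[y,w]$. By (E1) this would give $h(G)\ge\log2$, contrary to the hypothesis. Thus $[y,w]$ is $G$-invariant. It has positive $\nu_1$-measure, so by ergodicity it contains $S_1$, and the claim is proved. Symmetrically, $S_2$ lies in a $G$-invariant closed interval to the right of $z$.

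Let $J'$ and $J''$ be the smallest $G$-invariant closed intervals containing $S_1$ and $S_2$. They lie on opposite sides of $z$. By minimality,
$$G(J')=J',\qquad G(J'')=J'',\qquad F(J')\supseteq J'',\qquad F(J'')\supseteq J'.$$
Hence $J'=G(J')\supseteq F(J'')\supseteq J'$, so $F(J'')=J'$. Likewise $F(J')=J''$.
\end{proof}

Iterating the lemma, we reach a return map of large entropy on an interval whose length is only polynomially small in the period.

\begin{proposition}\label{tower}
There exists $\gamma=\gamma(d)>0$ with the following property. Let $f\in\NN_d$, and let $\mu$ be an ergodic invariant probability measure on $[0,1]$ with $h_\mu(f)>0$. Then there is a cycle, of period $p$ and with return map $F:J\to J$, such that:
\begin{enumerate}
\item $h(F)\ge\max\{\frac12\log2,\ p\,h_\mu(f)\}$;
\item either $p=1$ or $h_\mu(f)<1/p$;
\item $|J|\ge p^{-\gamma}$.
\end{enumerate}
\end{proposition}

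\begin{proof}
We construct cycles of periods $1,2,4,\dots$ and of full $\mu$-measure, starting with $[0,1]$. Suppose that the cycle of period $p$ is given. Since $\mu$ has no atoms, $\nu:=p\,\mu|_J$ is an ergodic probability measure for $F$, with entropy $p\,h_\mu(f)$. In particular $h(F)\ge p\,h_\mu(f)$.

If $h(F)\ge\frac12\log2$, we stop. Otherwise we take $J',J''$ from Lemma \ref{split} and consider the intervals $f^i(J')$, $0\le i<2p$. Their interiors are disjoint: a non-degenerate overlap of $f^i(J')$ and $f^i(J'')$, with $i<p$, would be mapped by $f^{p-i}$ to a non-degenerate overlap of $J''$ and $J'$. So they form a cycle of period $2p$, which has full measure by ergodicity.

The process stops because $h_\mu(f)>0$, and then 1.\ holds. If it stops at $p>1$, the previous stage gives $\frac p2h_\mu(f)<\frac12\log2$, which implies 2.

To prove 3., we compare two consecutive cycles. Since $F$ has positive entropy on $J'\cup J''$, it has a turning point in one of these intervals, say $J'$. By Proposition \ref{bounds}(2),
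$$|J'|\le\Lambda|J''|\le\Lambda^2\left(\frac{|J'|}{|J|}\right)^{1/d}|J'|.$$
Hence $|J'|\ge\Lambda^{-2d}|J|$ and $|J''|\ge\Lambda^{-2d-1}|J|$. Each interval of the new cycle lies in some $J_i$ and is mapped onto $J'$ or $J''$ by $f^{p-i}$. By Proposition \ref{bounds}(1), its length is at least $\Lambda^{-2d-2}|J|$. So 3.\ holds with $\gamma:=(2d+2)\log_2\Lambda$.
\end{proof}

\section{Regularity of the entropy}\label{regularity}

\subsection{H\"older continuity}

We can now prove Theorem \ref{main}. Let $\Lambda$ be given by Proposition \ref{bounds}, and let $\beta$ be the corresponding exponent in Proposition \ref{base}. Set
$$\alpha:=\min\left\{\frac\beta2,\ \frac1{2+2\gamma}\right\},\qquad\delta:=\|f-g\|.$$
Since $h(f)\le\log(d+1)$, we may assume that $0<\Lambda\sqrt\delta<1/2$. By the variational principle, it is enough to show that
$$h(g)\ge h_\mu(f)-C\delta^\alpha$$
for every ergodic measure $\mu$ with $h_\mu(f)>0$. Take the cycle given by Proposition \ref{tower}. There are two cases.

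\begin{enumerate}
\item If $p^{1+\gamma}>\delta^{-1/2}$, then $p>1$, and so $h_\mu(f)<1/p<\delta^\alpha$. The inequality holds because $h(g)\ge0$.

\item If $p^{1+\gamma}\le\delta^{-1/2}$, then
$$\frac{\Lambda p\delta}{|J|}\le\Lambda p^{1+\gamma}\delta\le\Lambda\sqrt\delta<\frac12.$$
Let $\pi:[0,1]\to J$ be the nearest point projection, and put $G:=\pi\circ g^p|_J$. By Proposition \ref{bounds}(3), after rescaling $J$ to $[0,1]$ the maps $F$ and $G$ are at distance at most $\Lambda\sqrt\delta$. Propositions \ref{base} and \ref{tower} then give
$$h(G)\ge h(F)-C\delta^{\beta/2}\ge p\,h_\mu(f)-C\delta^\alpha.$$
An ergodic $G$-invariant measure of positive entropy has no atoms, so it gives zero mass to $G^{-1}(\partial J)$. Outside this set $G=g^p$. Hence the measure is also invariant for $g^p$, with the same entropy. It follows that $h(G)\le h(g^p)=p\,h(g)$, and we divide by $p$.
\end{enumerate}
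This proves Theorem \ref{main}, and with it Theorem \ref{poly}. \qed

\subsection{Families of maps}

\noindent\textit{Proof of Corollary \ref{analytic}.}
By compactness, it suffices to work near a point $t_0\in K$. If $f_{t_0}$ is constant, then the nearby maps are contractions and have zero entropy.

Otherwise, choose a small closed complex neighbourhood $\Omega$ of $[0,1]$ such that $f_{t_0}'$ has no zeros on $\partial\Omega$. For $t$ near $t_0$, write $f_t'=P_tu_t$, where $P_t$ is the monic polynomial having the same zeros as $f_t'$ in $\Omega$. Its degree is independent of $t$. The holomorphic functions $u_t$ and $1/u_t$ are uniformly bounded on $\partial\Omega$, and hence on $\Omega$. By Cauchy's estimates, the first two derivatives of $\log|u_t|$ are uniformly bounded on $[0,1]$. Thus all these $f_t$ belong to a single class $\NN_d$. Since $\|f_t-f_{t'}\|=O(|t-t'|)$, Theorem \ref{main} applies. \qed

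\medskip
\noindent\textit{Proof of Corollary \ref{locus}.}
We use an observation of Moreira \cite{Mo}. The function $t\mapsto h(f_t)$ is $\alpha$-H\"older and not constant on $I$, so it maps $I$ onto a non-degenerate interval. It takes only countably many values on $I\setminus\EE$. Hence the image of $\EE\cap I$ has positive length, and $\EE\cap I$ has positive $\alpha$-dimensional Hausdorff measure. \qed

\subsection{An upper bound for the exponent}

Finally, we prove Proposition \ref{sharp}. For $d$ even, consider
$$f(x):=1-(2x-1)^d,\qquad g:=(1-\delta)f,\qquad0<\delta\le\tfrac14.$$
Then $h(f)=\log2$, $f'(0)=2d$ and $\|f-g\|=\delta$. By concavity, $g(x)\ge\frac32x$ on $[0,\frac12]$. So $[\delta,1-\delta]$ is invariant for $g$, and it absorbs all orbits except those of $0$ and $1$.

Fix $\lambda\in(1,2d)$. For all small $\delta$, we have $g(x)\ge\lambda x$ on a right neighbourhood of $0$ which does not depend on $\delta$. Hence there is an integer
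$$k=\frac{\log(1/\delta)}{\log\lambda}+O(1)$$
such that no orbit in $[\delta,1-\delta]$ has $k$ consecutive points in $[0,\frac12]$. The number of laps of $g^n$ on this interval is at most the number of itineraries of length $n$. Therefore
$$h(g)\le\frac1k\log(2^k-1)\le\log2-\frac{2^{-k}}k.$$
Letting $\delta\to0$, we see that any H\"older exponent satisfies $\alpha\le\log2/\log\lambda$. The claim follows by letting $\lambda\to2d$. \qed

\end{document}
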